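# Almost-polynomial hardness of Densest k-Subgraph unless NP has quasi-polynomial algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $\varepsilon>0$, Densest $k$-Subgraph on $N$-vertex graphs cannot be approximated within $2^{(\log N)^{1-\varepsilon}}$ unless NP has quasi-polynomial-time algorithms. The best previous worst-case result obtained this ratio from the hypothesis that 3SAT needs time $2^{n^{1-o(1)}}$. Our reduction is deterministic and rests on a new quasi-random PCP. As consequences, we determine which Boolean languages admit a constant-factor approximation for Max $k$-Weight CSP, and we show that the factor 2 for Densest At-Least-$k$-Subgraph is optimal.

## 1. Introduction

### 1.1 Background

In Max $k$-Weight CSP, one sets at most $k$ Boolean variables to 1 so as to maximize the weight of satisfied constraints. Kar, Saha and Sahu [KSS26] classified the constraint languages for which this problem has an efficient parameterized approximation scheme. Their hard instances have a gap of one constraint, which leaves open how well the hard languages can be approximated.

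The basic hard language is binary AND. It gives **Densest $k$-Subgraph** (D$k$S): find $k$ vertices of an $N$-vertex graph that span the most edges. The best known approximation ratio is $N^{1/4+\varepsilon}$ [BCCFV10]. Proving strong hardness from a standard assumption about NP is a long-standing problem. The known lower bounds for polynomial-time algorithms are as follows.

| Ratio excluded | Assumption | Source |
|---|---|---|
| some constant $>1$ | NP has no randomized subexponential algorithms | [Kho06] |
| some constant $>1$ | a "Weighted Cut Gap" problem is NP-hard, and P $\ne$ NP | [Ras26] |
| every constant | Small-Set Expansion Hypothesis | [RS10] |
| every constant, and beyond | average-case hypotheses | [AAMMW11], after [Fei02] |
| $2^{(\log N)^{\delta}}$ for some $\delta>0$ | a conjecture on 2-CSPs | [CDGT23] |
| $N^{1/(\log\log N)^{c}}$ | Exponential Time Hypothesis (ETH) | [Man17] |
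| $2^{(\log N)^{1-\varepsilon}}$ | 3SAT needs time $2^{n^{1-o(1)}}$ | [Man26] |

Refutations of ETH were announced in October 2026 (see [MIT26]), and the last row is Manurangsi's replacement for the row above it. To our knowledge, hardness for every constant factor was not known even under $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$.

### 1.2 Results

Write $\mathrm{QP}=\mathrm{DTIME}(2^{\operatorname{polylog} n})$ and $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

**Theorem 1.** The following hold even for bipartite graphs.

- (a) Unless $\mathrm{NP}\subseteq\mathrm{QP}$, for every $\varepsilon>0$, no quasi-polynomial-time algorithm approximates D$k$S within $2^{(\log N)^{1-\varepsilon}}$.
- (b) Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, no polynomial-time algorithm approximates D$k$S within $N^{1/(\log\log N)^{22}}$.

The same statements hold for randomized algorithms, with the corresponding randomized classes. Part (b) recovers the form of the ETH-based ratio from a much weaker assumption.

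Theorem 1 follows from a quasi-random PCP, which we state as a reduction to hypergraphs.

**Theorem 2.** There is a deterministic algorithm that takes a 3CNF formula $\varphi$ on $n$ variables, with $n$ sufficiently large, and a prime $p\ge n$. In time $p^{O(\log^{21}n)}$ it outputs sets $U,W$ with $|W|\ge p^3$ and a map $q:U\times\mathbb F_p\to W$, with the following properties.

- **Completeness.** If $\varphi$ is satisfiable, there is $S\subseteq W$ of density at most $2/p$ such that, for at least a $p^{-22}/2$ fraction of $\omega\in U$, the $p$ points $q(\omega,x)$ are distinct and all lie in $S$.
- **Soundness.** If $\varphi$ is unsatisfiable, then for all distinct $x_1,\dots,x_{23}\in\mathbb F_p$ and all $f_1,\dots,f_{23}:W\to[0,1]$,
$$\Big|\mathbb E_{\omega}\prod_{i}f_i(q(\omega,x_i))-\prod_i\mathbb E f_i\Big|\le p^{-23}.$$

Quasi-random PCPs were introduced by Khot [Kho06]. In his construction and its recent variant [SVP26], a set of density $\mu$ contains all $d$ queries with probability about $\mu^{d-1}$ in the satisfiable case. In Theorem 2 the exponent stays at 22 while the number of queries grows without bound. This difference produces a large gap for graphs.

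Following [KSS26], we require the variables within a constraint to be distinct. A relation that excludes the all-zero tuple is *accessible* if each of its tuples has a 1 in some coordinate $i$ for which the unit tuple $e_i$ belongs to the relation.

**Corollary 3.** Let $\Gamma$ be a finite Boolean language of arity at most $d$. If every relation of $\Gamma$ that excludes the all-zero tuple is accessible, then Max $k$-Weight CSP$(\Gamma)$ has a polynomial-time $O(d)$-approximation. Otherwise, unless $\mathrm{NP}\subseteq\mathrm{QP}$, it has no polynomial-time $2^{(\log N)^{1-\varepsilon}}$-approximation for any $\varepsilon>0$, where $N$ is the input size.

Densest At-Least-$k$-Subgraph asks for a subgraph on at least $k$ vertices with the largest ratio of edges to vertices. It has a 2-approximation [KhS09]. Matching hardness was known under small-set expansion and planted clique hypotheses; see [LMT26].

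**Corollary 4.** Unless $\mathrm{NP}\subseteq\mathrm{QP}$, Densest At-Least-$k$-Subgraph has no polynomial-time $(2-\varepsilon)$-approximation for any $\varepsilon>0$.

We do not prove hardness under $\mathrm P\ne\mathrm{NP}$, or against algorithms that are fixed-parameter tractable in $k$. Unlike Manurangsi's instances, our satisfiable instances contain no $k$-clique. This is unavoidable in Theorem 1(a), since instances with a $k$-clique have a quasi-polynomial approximation scheme [FS97].

### 1.3 Outline

An element of $W$ is a pair $(v,z)$. Here $v$ is a location in an encoded witness, and $z$ is a linear functional of the data visible near $v$. The set $S$ consists of the pairs where $z$ evaluates to zero. We arrange that the $p$ values along a hyperedge form a polynomial in $x$ of bounded degree, so that they all vanish with probability $p^{-O(1)}$. There are two obstacles.

First, the usual low-degree extension has unbounded degree on general lines, while axis-parallel lines expand poorly. We instead encode the witness as a **linear combination of minors** of a matrix. A minor is affine along every line whose direction has rank one, and these lines form a very good expander.

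Second, a set defined by the location alone, such as a hyperplane, contains whole lines more often than $S$ does. We therefore visit the points with parameters
$$a+\frac{b}{\gamma+x},\qquad x\in\mathbb F_p,$$
where $\gamma$ is random in a large extension field. The denominators can be absorbed into $z$, so the intended solution keeps bounded degree. Yet any constant number of these points look independent to product tests. We prove this by Peluse's degree-lowering method [Pel19, PP24].

We also use sum-check [LFKN92], Fourier decoding in the style of Håstad [Hås01], and noise that suppresses matrices of high rank, as in Khot and Saket [KS14]. The proof does not use the PCP theorem.

## 2. Conventions

Let $F=\mathbb F_p$. Section 3 fixes an integer $m=\Theta(\log n)$, so in particular $m<p$. Let $L$ be the field of size
$$Q=p^r,\qquad r=C_0m^4,$$
where $C_0$ is a sufficiently large absolute constant. Implied constants do not depend on $C_0$, except in bounds on size and running time. Random choices are uniform and independent unless stated otherwise. The $F$-linear dual of a space $X$ is written $X^\vee$.

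We use the commutative ring $\mathcal R=L\otimes_F L$. It contains two copies of $L$, namely $L_1=L\otimes1$ and $L_2=1\otimes L$. An element of $\mathcal R$ can be viewed as an $r\times r$ matrix over $F$, so it has a *rank*. Multiplication by $a\otimes b$ with $a,b\neq0$ preserves rank.

We use the Schwartz–Zippel lemma in the following form.

**(SZ)** A nonzero polynomial of total degree at most $\Delta$, with coefficients in an $\mathcal R$-module, vanishes with probability at most $\Delta/Q$ when each variable is drawn from a specified one of $L_1,L_2$.

The usual induction proves this, because the module is a vector space over each $L_c$.

## 3. A rank gap

The following lemma is a form of the pseudo-moment reduction of [Rank26]. We include a short proof.

**Lemma 5.** In time $\operatorname{poly}(n,\log p)$ one can construct a linear space $\mathcal C$ of square matrices over $F$ with the following properties. If $\varphi$ is satisfiable, $\mathcal C$ contains a matrix of rank one. Otherwise every nonzero matrix in $\mathcal C$ has rank at least 25.

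*Proof.* A *term* is the indicator function of a subcube of $\{0,1\}^n$. Its *width* is the number of fixed variables.

Consider linear functionals $\lambda$ on the functions $\{0,1\}^n\to F$ of degree at most 200. Require $\lambda$ to vanish on every term of width at most 200 whose fixed variables falsify a clause. Let $\mathcal C$ consist of the resulting matrices $(\lambda(\alpha\beta))_{\alpha,\beta}$, indexed by terms of width at most 100. Evaluation at a satisfying assignment gives a matrix of rank one.

Suppose $\varphi$ is unsatisfiable and $\lambda\ne0$. Choose a multilinear monomial $x_B$ of least degree $s=|B|$ with $\lambda(x_B)\ne0$.

If $s\ge25$, take the rows $x_A$ and columns $x_{B\setminus A'}$, where $A,A'\subseteq B$ have size $\lfloor s/2\rfloor$. By minimality, the entry is nonzero exactly when $A=A'$. So the rank is at least $\binom{s}{\lfloor s/2\rfloor}\ge25$.

Now suppose $s\le24$. Call a term *live* if $\lambda$ is nonzero on it. We claim that a live term $\alpha$ of width $w\le97$ contains two disjoint live terms of width at most $w+3$.

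By linearity, for each $i$ there is a bit $\sigma_i$ such that $\alpha\cdot[x_i=\sigma_i]$ is live. The assignment $\sigma$ falsifies some clause. By linearity again, some assignment $\tau$ to the variables of that clause makes $\alpha\cdot[\tau]$ live. This $\tau$ satisfies the clause, so $\tau_i\ne\sigma_i$ for some $i$. The terms $\alpha\cdot[\tau]$ and $\alpha\cdot[x_i=\sigma_i]$ prove the claim.

Starting from $x_B$ and splitting 24 times gives 25 pairwise disjoint live terms of width at most 96. They index a nonsingular diagonal submatrix. ∎

Let $m$ be the least integer such that $2^m$ is at least the number of rows of these matrices. Let $\mathcal I$ be the family of $m$-subsets of $[2m]$. After padding with zeros, $\mathcal C\subseteq F^{\mathcal I\times\mathcal I}$. Fix a linear operator $\Phi$ on $F^{\mathcal I\times\mathcal I}$ with kernel $\mathcal C$.

## 4. Encoding by minors

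### 4.1 Polynomials and equations

Let $V$ be a $4m\times2m$ matrix of variables. It consists of four $m\times 2m$ blocks $M_1,M_2,X_1,X_2$, stacked in this order. For $c\in\{1,2\}$, *side $c$* is the $2m\times2m$ matrix formed by $M_c$ and $X_c$.

A *point* is an element of $\mathcal V=L^{4m\times2m}$. When we evaluate a polynomial over $\mathcal R$, **field elements belonging to side $c$ are read in $L_c$.**

For $I\in\mathcal I$, let $[M]_I$ be the maximal minor of $M$ on the columns $I$. For $A\in\mathcal R^{\mathcal I\times\mathcal I}$, put
$$\tilde A(V)=\sum_{I,J}A_{I,J}[M_1]_I[M_2]_J.$$
Similarly, put
$$\tilde\Phi(V)=\sum_{I',J',I,J}\Phi_{(I',J'),(I,J)}\,[X_1]_{I'}[X_2]_{J'}[M_1]_I[M_2]_J.$$
Distinct maximal minors have disjoint sets of monomials, so $\tilde A=0$ only if $A=0$.

Write $V[i\leftarrow y]$ for $V$ with its $i$th row $V_i$ replaced by $y$. Consider the following identities for a tuple $G=(G_0,\dots,G_{2m+1})$ of polynomials over $\mathcal R$.

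- **(E1)** $G_0(V)=G_0(V[i\leftarrow0])$, for $i>2m$.
- **(E2)** $G_0(V)=\sum_{j=1}^{2m}V_{ij}\,G_0(V[i\leftarrow e_j])$, for $i\le2m$.
- **(E3)** $G_0(V[i\leftarrow V_{i'}])=0$, for distinct rows $i,i'$ of the same block $M_c$.
- **(E4)** $G_1(V)=\tilde\Phi(V)\,G_0(V)$.
- **(E5)** $G_{i+1}(V)=\sum_{j=1}^{2m}G_i(V[i\leftarrow e_j])$, for $1\le i\le2m$.
- **(E6)** $G_{2m+1}(V)=0$.

**Lemma 6.** The solutions of (E1)–(E6) are exactly the tuples in which $G_0=\tilde A$ with $\Phi A=0$, and the other polynomials are defined by (E4) and (E5). In particular, a nonzero solution has $A\ne0$.

*Proof.* Identities (E1)–(E3) say that $G_0$ does not depend on $X_1,X_2$, and is multilinear and alternating in the rows of each $M_c$. These are exactly the polynomials $\tilde A$.

Summing $[M]_I[M]_{J}$ over all $m\times 2m$ matrices $M$ whose rows are standard unit vectors gives $m!$ if $I=J$, and 0 otherwise. Hence (E4) and (E5) give
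$$G_{2m+1}=(m!)^2\sum_{I',J'}(\Phi A)_{I',J'}[X_1]_{I'}[X_2]_{J'}.$$
Since $p>m$, this vanishes exactly when $\Phi A=0$. ∎

**Lemma 7.** Suppose $\varphi$ is unsatisfiable, $A\neq0$ and $\Phi A=0$. Then
$$\Pr_{v\in\mathcal V}[\operatorname{rank}\tilde A(v)<25]\le 2mp^{25}/Q.$$

*Proof.* View $A$ as an element of $L^{\mathcal I}\otimes_F L^{\mathcal I}$. In an $F$-basis of $L$, it is a block matrix whose $r^2$ blocks lie in $\mathcal C$. Some block is nonzero, so $A$ has rank at least 25. Write $A=\sum_j\alpha_j\otimes\beta_j$, with both families linearly independent over $F$.

We have $\tilde A(v)=(\mathrm{ev}_1\otimes \mathrm{ev}_2)A$, where $\mathrm{ev}_c(\alpha)=\sum_I\alpha_I[M_c]_I$ is evaluated at $v$. By (SZ), $\mathrm{ev}_1$ kills a fixed nonzero vector with probability at most $m/Q$. So, except with probability $mp^{25}/Q$, it is injective on the $F$-span of $\alpha_1,\dots,\alpha_{25}$. In that case $(\mathrm{ev}_1\otimes\mathrm{id})A$ has rank at least 25. Now apply the same argument to the independent map $\mathrm{ev}_2$. ∎

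### 4.2 Local degree and views

A *direction* is a tuple $(u,w)=(u_1,u_2,w_1,w_2)$ of four vectors of length $2m$. Let $uw^{\mathsf T}$ denote the $4m\times2m$ matrix whose side $c$ is $u_cw_c^{\mathsf T}$. For $t=(t_1,t_2)$, put $tw=(t_1w_1,t_2w_2)$. The quantities $u_c,w_c,t_c$ belong to side $c$.

A polynomial $g$ has *local degree at most $D$* if the formal polynomial $g(V+u(tw)^{\mathsf T})$ has degree at most $D$ in each of $t_1,t_2$. Three facts are immediate.

- A minor has local degree at most 1, since a determinant with two proportional rows vanishes.
- Local degree bounds add under multiplication.
- Replacing a row by a constant vector does not increase local degree. It has the effect of setting one entry of $u$ to zero.

Thus $\tilde A$ has local degree at most 1 and $\tilde\Phi$ has local degree at most 2. It follows that **every solution of (E1)–(E6) has local degree at most 3.**

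A *view* is a tuple $P$ of $2m+2$ polynomials over $\mathcal R$ in the entries of $(u,w)$. We require that, in each monomial and for each $c$, the degrees in $u_c$ and $w_c$ are equal and at most 3. The views form an $\mathcal R$-module $\Lambda$ with
$$\dim_F\Lambda=O(m^{13}r^2)=O(m^{21}).$$
Write $P(0)$ for the tuple of constant terms of $P$, and $\operatorname{val}P\in\mathcal R$ for its entry with index 0.

For any polynomial tuple $G$ and any point $v$, define
$$G\langle v\rangle(u,w)=G(v+uw^{\mathsf T}).$$
If $G$ has local degree at most 3, this is a view, and $\operatorname{val}G\langle v\rangle=G_0(v)$.

At $V=v$, each of (E1)–(E6) is a linear relation among values $G_j(v')$, where $v'$ differs from $v$ in at most one row. For each such $v'$, fix a representation $v'=v+uw^{\mathsf T}$. Given a view $P$, replace $G_j(v')$ by the value of the $j$th polynomial of $P$ at $(u,w)$, and list the differences of the two sides of all the equations. This defines a linear map
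$$E_v:\Lambda\to\mathcal E,\qquad \mathcal E=\mathcal R^{O(m^2)}.$$
Whenever $G\langle v\rangle$ is a view, $E_vG\langle v\rangle=0$ holds exactly when $G$ satisfies all the equations at $v$.

A *plane* is a triple $\Pi=(v^0,u,w)$ consisting of a point and a direction over $L$. Put $\Pi(t)=v^0+u(tw)^{\mathsf T}$ for $t\in L^2$. Let $\mathcal H$ be the space of $(2m+2)$-tuples of polynomials over $\mathcal R$ in $s=(s_1,s_2)$, of degree at most 3 in each variable. Define the linear map
$$\pi_{\Pi,t}:\Lambda\to\mathcal H,\qquad (\pi_{\Pi,t}P)(s)=P(u,(s-t)w).$$
It satisfies
$$(\pi_{\Pi,t}P)(t)=P(0),\qquad \pi_{\Pi,t}\,G\langle\Pi(t)\rangle=G\circ\Pi. \tag{1}$$

**Lemma 8.** For $g:\mathcal V\to[0,1]$ and a random plane $\Pi$, the average $\mathbb E_t\,g(\Pi(t))$ has mean $\mathbb Eg$ and variance at most $2/Q$.

*Proof.* The mean is clear. Fix a nontrivial additive character $\psi$ of $L$. Every character of $\mathcal V$ has the form $\psi(\sum_{i,j}B_{ij}v_{ij})$ with $B\in\mathcal V$. It survives averaging over $t$ only if $u_c^{\mathsf T}B_cw_c=0$ for both sides $B_c$ of $B$. For $B\ne0$ this has probability at most $2/Q$. Parseval's identity in $v^0$ gives the bound. ∎

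## 5. Soundness of the plane test

Because $Q$ is so large, we can afford a low-degree test that loses exponentially in the dimension. See [CMS20] for related axis-parallel tests.

**Lemma 9.** Let $K_1,\dots,K_\nu\in\{L_1,L_2\}$. Let $f$ be a function, with values in an $\mathcal R$-module, defined on a subset of $K_1\times\dots\times K_\nu$ of density $\alpha>0$. Suppose that on each axis-parallel line, $f$ agrees wherever it is defined with a univariate polynomial of degree at most 3.

If $Q\ge\nu(12\nu/\alpha)^{6\nu}$, then some polynomial of degree at most 3 in each variable agrees with $f$ on a set of density at least $(\alpha/12\nu)^{\nu+1}$.

*Proof.* All polynomials in this proof have degree at most 3 in each variable. A list of polynomials *covers* a point if one of them agrees with $f$ there. Put $\eta=\alpha/(6\nu)$, so that $Q\ge\nu(2/\eta)^{6\nu}$.

We prove the following by induction on $j\le\nu$. For any partial function of $j$ variables with the stated property on lines, some list of at most $(2/\eta)^j$ polynomials covers its domain except for a set of density at most $3j\eta$. For $j=\nu$, the list covers density at least $\alpha/2$, and the lemma follows by averaging.

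The case $j=0$ is trivial. For the inductive step, write points as $(z,t)$ with $t\in K_j$. For each $t$, take a list $\mathcal L_t$ of size at most $T=(2/\eta)^{j-1}$ for the corresponding slice. Let $\mathcal L$ consist of all polynomials $G(z,t)$ such that $G(\cdot,t)\in\mathcal L_t$ for at least $\eta Q$ values of $t$.

*Size of the list.* Each $G\in\mathcal L$ determines at least $\eta Q$ of the at most $TQ$ pairs $(t,g)$ with $g\in\mathcal L_t$. Two distinct polynomials share at most three pairs. If $\mathcal L$ had $J=\lfloor2T/\eta\rfloor+1$ distinct members, they would determine at least $J\eta Q-3\binom J2>TQ$ pairs. Hence $|\mathcal L|\le2T/\eta$.

*Coverage.* Five values $y_0,\dots,y_4$ at distinct positions $t_0,\dots,t_4$ lie on a cubic exactly when
$$\sum_i y_i\prod_{i'\ne i}(t_i-t_{i'})^{-1}=0.$$
Call a tuple $(t_0,\dots,t_4)$ of distinct positions *accidental at $z$* if there are $g_i\in\mathcal L_{t_i}$ such that the values $g_i(z)$ satisfy this relation but the polynomials $g_i$ do not. By (SZ), a fixed tuple is accidental at a random $z$ with probability at most $3\nu T^5/Q\le\eta^6$. Discard every $z$ with more than $\eta^5Q^5$ accidental tuples. By Markov's inequality, this loses density at most $\eta$.

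Fix a remaining $z$. Let $B$ be the set of $t$ for which $\mathcal L_t$ covers $(z,t)$, and for each such $t$ choose a covering polynomial $g_t$. If $|B|\le2\eta Q$, discard these points.

Otherwise $B$ contains at least $(\eta Q)^4$ ordered quadruples of distinct elements. One of them, $(t_1,\dots,t_4)$, extends to an accidental tuple for at most $\eta Q$ values of $t_0$. Let $G$ interpolate $g_{t_1},\dots,g_{t_4}$. The values $f(z,t)$ lie on a cubic, so $G(\cdot,t)=g_t$ for all but $\eta Q$ elements $t\in B$. Thus $G\in\mathcal L$, and it covers those points.

The additional uncovered density is at most $\eta+2\eta$, as required. ∎

Call a view $P$ *admissible at $v$* if
$$P\ne0,\qquad E_vP=0,\qquad \operatorname{rank}(\operatorname{val}P)<25.$$

**Proposition 10.** Suppose $\varphi$ is unsatisfiable. Give each point $v$ a view $P_v$ that is zero or admissible at $v$, and give each plane $\Pi$ an element $h_\Pi\in\mathcal H$. Then
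$$\Pr_{\Pi,t}\big[P_{\Pi(t)}\ne0\ \text{ and }\ \pi_{\Pi,t}P_{\Pi(t)}=h_\Pi\big]\le p^{-1200}.$$

*Proof.* Say that $(\Pi,t)$ *passes* if the event holds. Suppose the passing probability exceeds $\epsilon=p^{-1200}$. The point $v=\Pi(t)$ is uniform and independent of $(t,u,w)$. Let $B_0$ be the set of points $v$ whose conditional passing probability is at least $\epsilon/2$. It has density at least $\epsilon/2$.

*Step 1: find a global polynomial.* Choose a point $v^0$, and choose directions $(u^j,w^j)$ and parameters $\tau^j\in L^2$ for $1\le j\le4m^2$. Put
$$v(\tau)=v^0+\sum_j u^j(\tau^jw^j)^{\mathsf T}.$$
Let $\Pi^j$ be the plane with direction $(u^j,w^j)$ whose base point is this sum with the $j$th summand omitted. It does not depend on $\tau^j$.

Conditional on $v(\tau)$, the triples $(\tau^j,u^j,w^j)$ are independent and uniform. So, with probability at least $(\epsilon/2)^{4m^2+1}$, the point $v(\tau)$ lies in $B_0$ and every pair $(\Pi^j,\tau^j)$ passes.

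A random matrix $u_cw_c^{\mathsf T}$ lies in a given proper subspace of $L^{2m\times2m}$ with probability at most $2/Q$. Hence, except with probability $16m^2/Q$, the chosen directions give a basis on each side. We can therefore fix $v^0$ and the directions so that $\tau\mapsto v(\tau)$ is an affine bijection on each side, and the event above holds for a $p^{-O(m^2)}$ fraction of $\tau$.

On that set, define $f(\tau)=P_{v(\tau)}(0)$. By (1), $f(\tau)=h_{\Pi^j}(\tau^j)$ for every $j$. So Lemma 9 applies with $\nu=8m^2$, provided $C_0$ is large enough. Changing coordinates back, we obtain a polynomial tuple $G(V)$ of total degree at most $\Delta=24m^2$ and a set $B_1\subseteq B_0$ of density $p^{-O(m^4)}$ such that
$$G(v)=P_v(0)\qquad(v\in B_1).$$

*Step 2: recover entire views.* With probability at least $p^{-O(m^4)}$, a random pair $(\Pi,t)$ passes and has $v=\Pi(t)\in B_1$. In that case $h_\Pi(t)=G(\Pi(t))$.

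By (SZ), the probability that this equality holds while $h_\Pi\ne G\circ\Pi$ is at most $\Delta/Q$. Outside that event, $\pi_{\Pi,t}P_v=G\circ\Pi$. Evaluating at $s=t+(1,1)$ gives
$$P_v(u,w)=G\langle v\rangle(u,w).$$
Given $v$, the direction is uniform. By (SZ), the probability that this last equality holds while $P_v\ne G\langle v\rangle$ is at most $2\Delta/Q$. For large $C_0$, it follows that
$$B_2=\{v:P_v=G\langle v\rangle\ne0\}$$
has density at least $p^{-O(m^4)}$.

*Step 3: reach a contradiction.* The tuple $G$ is nonzero and satisfies (E1)–(E6) at every point of $B_2$. These equations have degree at most $\Delta+4m$ in $V$, so by (SZ) they hold identically. Lemma 6 gives $G_0=\tilde A$ with $A\ne0$ and $\Phi A=0$. On $B_2$, the element $\tilde A(v)=\operatorname{val}P_v$ has rank less than 25. For large $C_0$, this contradicts Lemma 7. ∎

## 6. Fractional-linear parametrizations fool product tests

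**Lemma 11.** For every $d\ge2$ there is $c>0$, depending only on $d$, with the following property. Fix distinct $x_1,\dots,x_d\in F$. Choose $a,b\in L^2$ and $\gamma\in L\setminus F$ at random, and put $t_i=a+b/(\gamma+x_i)$. Then, for all $f_i:L^2\to\mathbb C$ with $|f_i|\le1$,
$$\Big|\mathbb E\prod_if_i(t_i)-\prod_i\mathbb Ef_i\Big|=O_d(Q^{-c}).$$

The proof follows the degree-lowering method of [Pel19, PP24].

**Notation and two standard inequalities.** Let $H=L^2$. In this section, *bounded* means bounded by 1 in absolute value. Put $\partial_hf(y)=f(y+h)\overline{f(y)}$. For $h\in H^s$, put $\partial_h=\partial_{h_1}\cdots\partial_{h_s}$. The Gowers norms are defined by
$$\|f\|_{U^s}^{2^s}=\mathbb E_{y\in H,\,h\in H^s}\,\partial_hf(y).$$
We have $\|f\|_{U^1}=|\mathbb Ef|$. For bounded $f$ we also have $\|f\|_{U^2}^4=\sum_\chi|\hat f(\chi)|^4\le\max_\chi|\hat f(\chi)|$.

Let $\mathsf C$ denote complex conjugation. For $h^0,h^1\in H^s$ and $\iota\in\{0,1\}^s$, write $h^\iota=(h_1^{\iota_1},\dots,h_s^{\iota_s})$. If each $\beta_i$ is bounded and does not depend on $h_i$, then $s$ applications of Cauchy–Schwarz give the box inequality
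$$\Big|\mathbb E_{h}\Psi(h)\prod_{i=1}^s\beta_i(h)\Big|^{2^s}\le\mathbb E_{h^0,h^1}\prod_{\iota}\mathsf C^{|\iota|}\Psi(h^\iota). \tag{2}$$

For distinct $c_1,\dots,c_d\in L$ and bounded $f_i$, the generalized von Neumann inequality states that
$$\Big|\mathbb E_{a,b}\prod_if_i(a+c_ib)\Big|\le\min_i\|f_i\|_{U^{d-1}}. \tag{3}$$
For $d=2$, this holds because the two points are independent. For $d>2$, shift $a$ so that $c_d=0$ and apply Cauchy–Schwarz in $a$. The square of the left side is then at most $\mathbb E_h\mathbb E_{a,b}\prod_{i<d}\partial_{c_ih}f_i(a+c_ib)$. By induction and Hölder's inequality, this is at most $\|f_1\|_{U^{d-1}}^2$. The other indices are symmetric.

*Proof of Lemma 11.* Write $\mathcal T(f_1,\dots,f_d)=\mathbb E\prod_i f_i(t_i)$. Let $\eta_l$ be the supremum of $|\mathcal T-\prod_i\mathbb Ef_i|$ over bounded tuples in which $f_{l+1},\dots,f_d$ are scalar multiples of characters. We show that
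$$\eta_0=O_d(1/Q),\qquad \eta_l=O_d(\eta_{l-1}^{c'})\quad(1\le l\le d),$$
for some $c'=c'(d)>0$. The resulting bound on $\eta_d$ is the lemma.

*The case of characters.* Write the characters as $\psi\circ\lambda_i$, where each $\lambda_i:H\to L$ is $L$-linear. If all $\lambda_i$ are zero, there is no error. Otherwise the product of the means is zero, and the average over $b$ vanishes unless $\sum_i\lambda_i/(\gamma+x_i)=0$. The poles are distinct, so at most $d-1$ values of $\gamma$ satisfy this equation. Thus $\eta_0\le(d-1)/(Q-p)$.

*The dual function.* Fix $l\ge1$, put $\eta=\eta_{l-1}$, and take a tuple as in the definition of $\eta_l$. Replace the functions $f_i$ with $i\ne l$ by their means, one at a time. This telescoping shows that, at the cost of a factor $2d$, it suffices to bound $|\mathcal T|$ when some $f_i$ with $i\ne l$ has mean zero.

Let $\xi=(b,\gamma)$. The differences $t_i-t_l$ depend only on $\xi$, while $t_l$ is uniform and independent of $\xi$. Define
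$$D_\xi(y)=\prod_{i\ne l}f_i(y+t_i-t_l),\qquad D=\mathbb E_\xi D_\xi.$$
Then $\mathcal T=\mathbb E[f_lD]$. Putting $\overline D$ in position $l$ and applying (3) for each $\gamma$ gives
$$|\mathcal T|^2\le\mathbb E|D|^2\le\|D\|_{U^{d-1}}. \tag{4}$$
Putting the constant 1 in position $l$ gives
$$\|D\|_{U^1}\le\eta. \tag{5}$$
A multiplicative derivative of a character is constant. Hence, for every $s\ge0$, every $g\in H^s$ and every nontrivial character $\chi$, the definition of $\eta_{l-1}$ gives
$$\big|\mathbb E_{y,\xi}\,\partial_gD_\xi(y)\chi(y)\big|\le\eta. \tag{6}$$

*Degree lowering.* We claim that, for $s\ge0$ and $0<\delta\le 1$,
$$\|D\|_{U^{s+2}}\ge\delta\quad\Longrightarrow\quad\eta+\|D\|_{U^{s+1}}\ge(\delta/2)^{O_s(1)}. \tag{7}$$
Iterating (7), and using (4) and (5), gives the required bound on $\eta_l$.

To prove (7), put $\delta_1=\delta^{2^{s+2}}/2$. We have $\mathbb E_{h\in H^s}\|\partial_hD\|_{U^2}^4\ge2\delta_1$. So we can choose a character $\chi_h$ for each $h\in H^s$, and a set $B\subseteq H^s$ of density at least $\delta_1$, such that
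$$|\mathbb E_y\,\partial_hD(y)\chi_h(y)|\ge\delta_1\qquad(h\in B).$$
If $s=0$, this already proves (7). A trivial character gives $\|D\|_{U^1}\ge\delta_1$, and a nontrivial one gives $\eta\ge\delta_1$ by (6).

Let $s\ge1$. Choose numbers $\theta_h$, of absolute value 1 on $B$ and zero elsewhere, such that
$$\mathbb E_{y,h}\,\theta_h\chi_h(y)\,\partial_hD(y)\ge\delta_1^2.$$
Every factor of $\partial_hD(y)$ other than $D(y+\sum_i h_i)$ omits some $h_i$. Expand that one factor as an average over $\xi$. For each $(y,\xi)$, apply (2) with $\Psi(h)=\theta_h\chi_h(y)D_\xi(y+\sum_i h_i)$. Jensen's inequality, followed by a shift of $y$, gives
$$\delta_1^{2^{s+1}}\le\mathbb E_{h^0,h^1}\,1_B(h^0)\,\Big|\mathbb E_{y,\xi}\,\partial_{h^0-h^1}D_\xi(y)\prod_\iota\mathsf C^{|\iota|}\chi_{h^\iota}(y)\Big|.$$

Put $\delta_2=\delta_1^{2^{s+1}}/2$. If $\eta\ge\delta_2$, we are done. Otherwise, (6) shows that with probability at least $\delta_2$, we have $h^0\in B$ and the product of characters is trivial. Fix a value of $h^1$ for which this holds for a $\delta_2$ fraction of $h=h^0$. For those $h$, the character $\chi_h$ equals
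$$\chi'_h:=\prod_{\iota\ne0}\mathsf C^{|\iota|+1}\chi_{h^\iota}.$$
Each factor in this product omits some $h_i$. Therefore
$$\delta_2\delta_1^2\le\mathbb E_h\big|\mathbb E_y\,\partial_hD(y)\chi'_h(y)\big|^2=\mathbb E_{y,g,h}\,\partial_g\partial_hD(y)\,\chi'_h(g)\le\|D\|_{U^{s+1}}.$$
For the last inequality, fix $y$ and apply (2) in the $s+1$ variables $g,h_1,\dots,h_s$. Every factor except $D(y+g+\sum_i h_i)$ omits one of these variables. This proves (7). ∎

## 7. Proof of Theorem 2

### 7.1 Construction

Let $W=\mathcal V\times\Lambda^\vee$. Let $U$ be the set of all tuples $\omega$ consisting of:

- a plane $\Pi$;
- elements $a,b\in L^2$ and $\gamma\in L\setminus F$;
- a functional $\ell\in L^\vee$;
- functionals $Z_0,\dots,Z_{11}\in\Lambda^\vee$ and $Z\in\mathcal H^\vee$;
- functionals $Y_0,\dots,Y_{22}\in(\mathcal E\oplus L)^\vee$.

For $x\in F$, put
$$t_x=a+\frac b{\gamma+x},\qquad v_x=\Pi(t_x),\qquad\sigma_x=(\gamma+x)^3\otimes(\gamma+x)^3\in\mathcal R.$$
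Define the $F$-linear check map $C_x:\Lambda\to\mathcal E\oplus L$ by
$$C_xP=\big(E_{v_x}P,\ (\ell\otimes\mathrm{id})(\sigma_x\operatorname{val}P)\big).$$
Finally, set $q(\omega,x)=(v_x,z_x)$, where
$$z_x(P)=\sum_{j=0}^{11}x^jZ_j(\sigma_xP)+Z(\pi_{\Pi,t_x}P)+\sum_{j=0}^{22}x^jY_j(C_xP). \tag{8}$$

Elements of $U$ and $W$ are described by $O(m^{21})$ elements of $F$, and clearly $|W|\ge p^3$. The field $L$ can be constructed by exhaustive search, and all the maps are explicit. So the construction takes time $p^{O(\log^{21}n)}$.

### 7.2 Completeness

Let $A\in\mathcal C$ have rank one, and let $G$ be the corresponding solution from Lemma 6. Define
$$S=\{(v,z):z(G\langle v\rangle)=0\}.$$
By (SZ), $G_0(v)=0$ with probability at most $2m/Q$. So $S$ has density at most $1/p+2m/Q\le2/p$.

Fix $\Pi,a,b,\gamma$, and write $P_x=G\langle v_x\rangle$. Since $G$ has local degree at most 3, the view $G\langle\Pi(t)\rangle$ is a polynomial of degree at most 3 in each coordinate of $t$. The factor $\sigma_x$ clears the denominators on both sides. Since $x\in F$, it follows that $\sigma_xP_x$ is a polynomial in $x$ of degree at most 6, with coefficients in $\Lambda$. By (1), $\pi_{\Pi,t_x}P_x$ does not depend on $x$.

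The first two terms of (8), evaluated at $P_x$, therefore sum to a polynomial in $x$ of degree at most 17. Its 18 coefficients are linear in $(Z_0,\dots,Z_{11},Z)$. They all vanish with probability at least $p^{-18}$.

For the third term, we have $E_{v_x}P_x=0$. Since $A$ has rank one, $G_0$ is the product of a polynomial on side 1 and a polynomial on side 2, each with coefficients in $F$ and local degree at most 1. Hence
$$\sigma_x\operatorname{val}P_x=g_1(x)\otimes g_2(x)$$
for some $g_1,g_2\in L[x]$ of degree at most 3. With probability at least $p^{-4}$, the functional $\ell$ kills the four coefficients of $g_1$. In that case $C_xP_x=0$ for every $x$.

These two events are independent. So, with probability at least $p^{-22}$, every $q(\omega,x)$ lies in $S$.

The points $v_x$ are distinct whenever $b_1$, $u_1$ and $w_1$ are nonzero. This depends only on the choices we fixed, and has probability at least $1-3/Q\ge1/2$. This proves completeness.

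### 7.3 Soundness

Suppose $\varphi$ is unsatisfiable. Fix distinct $x_1,\dots,x_{23}$, and abbreviate $t_{x_i},v_{x_i},\sigma_{x_i},C_{x_i}$ by $t_i,v_i,\sigma_i,C_i$. Write $e_p(y)=\exp(2\pi\sqrt{-1}\,y/p)$. Expand each function in its second argument:
$$f_i(v,z)=\sum_{P\in\Lambda}\hat f_i(v,P)\,e_p(z(P)),\qquad \sum_P|\hat f_i(v,P)|^2\le1.$$

Fix $\Pi,a,b,\gamma$, and average $\prod_if_i(q(\omega,x_i))$ over the functionals $Z_j,Z,Y_j$. A tuple $\mathbf P=(P_1,\dots,P_{23})$ survives exactly when the following three conditions hold:
$$\sum_ix_i^j\,\sigma_iP_i=0\qquad(0\le j\le11), \tag{9}$$
$$\sum_i\pi_{\Pi,t_i}P_i=0, \tag{10}$$
$$C_iP_i=0\qquad(1\le i\le23). \tag{11}$$
For (11), we used the invertibility of the $23\times23$ Vandermonde matrix. Averaging also over $\ell$ leaves
$$\sum_{\mathbf P\text{ satisfying (9), (10)}}\rho(\mathbf P)\prod_i\hat f_i(v_i,P_i),\qquad \rho(\mathbf P)=\Pr_\ell[\text{(11) holds}]. \tag{12}$$
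The weight $\rho(\mathbf P)$ is zero unless $E_{v_i}P_i=0$ for all $i$. Since $\sigma_i$ preserves rank, we also have $\rho(\mathbf P)\le p^{-\operatorname{rank}(\operatorname{val}P_i)}$ for each $i$.

By (9), any 11 entries of $\mathbf P$ determine the other 12. Given an index $i$, split the other 22 indices into two groups of 11. Cauchy–Schwarz and Parseval's identity then give
$$\sum_{\mathbf P\text{ satisfying (9)}}\ \prod_{j\ne i}|\hat f_j(v_j,P_j)|\le1. \tag{13}$$

Let $\mathcal L_i(v)$ consist of the zero view together with all views $P$ that are admissible at $v$ and have $|\hat f_i(v,P)|\ge p^{-25}$. This list has at most $p^{50}+1$ members. We divide the terms of (12) into three classes.

**The zero tuple.** Its contribution is $\prod_ig_i(v_i)$, where $g_i(v)=\mathbb E_zf_i(v,z)$. Apply Lemma 11 for each fixed plane, and then apply Lemma 8. The expected contribution is
$$\mathbb E_\Pi\prod_i\mathbb E_t\,g_i(\Pi(t))+O(Q^{-c})=\prod_i\mathbb Ef_i+O(Q^{-c}+Q^{-1/2}).$$

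**Tuples with some $P_i\notin\mathcal L_i(v_i)$.** For such an index, $\rho(\mathbf P)\,|\hat f_i(v_i,P_i)|\le p^{-25}$. By (13), these tuples contribute at most $23p^{-25}$ in absolute value.

**Nonzero tuples with every $P_i\in\mathcal L_i(v_i)$.** By (13), these contribute at most 1 in absolute value. So it suffices to bound the probability, over $\Pi,a,b,\gamma$, that some such tuple satisfies (10).

Order each list, padding it with zeros to length $p^{50}+1$. Fix a list position for each $i$, and let $P^i_v$ be the view in that position of $\mathcal L_i(v)$. Fix also an index $i_0$. Consider the event
$$P^{i_0}_{\Pi(t_{i_0})}\ne0\qquad\text{and}\qquad\sum_i\pi_{\Pi,t_i}P^i_{\Pi(t_i)}=0. \tag{14}$$
Its indicator equals
$$1\big[P^{i_0}_{\Pi(t_{i_0})}\ne0\big]\cdot\mathbb E_{Z'\in\mathcal H^\vee}\prod_ie_p\big(Z'(\pi_{\Pi,t_i}P^i_{\Pi(t_i)})\big).$$
For fixed $\Pi$ and $Z'$, this is a product of bounded functions of the individual $t_i$. By Lemma 11, the probability of (14) changes by $O(Q^{-c})$ if the $t_i$ are made independent and uniform.

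In that independent experiment, for each plane $\Pi$, fix the values $t_i$ with $i\ne i_0$ that maximize the conditional probability of (14). Put
$$h_\Pi=-\sum_{i\ne i_0}\pi_{\Pi,t_i}P^i_{\Pi(t_i)}.$$
Proposition 10, applied to the views $P_v^{i_0}$, bounds the probability by $p^{-1200}$. A union bound over the list positions and $i_0$ shows that this class has expected contribution at most
$$23\,(p^{50}+1)^{23}\big(p^{-1200}+O(Q^{-c})\big)=O(p^{-50})$$
in absolute value, for large $C_0$.

The total error is at most $23p^{-25}+O(p^{-50})\le p^{-23}$. This proves Theorem 2. ∎

## 8. Hardness of approximation

### 8.1 Proof of Theorem 1

As in [Fei02, Kho06], we use the incidence graph of the hypergraph, with vertices copied to balance its sides. Put
$$K=2|U||W|,\qquad n_U=4p^{22}|W|,\qquad n_W=p|U|.$$
The left side has $n_U$ copies of each $\omega\in U$. The right side has $n_W$ copies of each element of $W$. Join every copy of $\omega$ to every copy of $q(\omega,x)$, for all $x\in F$. Set
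$$k=2K,\qquad T=Kp\,n_W.$$
The graph has $N$ vertices, where $p\le N\le p^{O(\log^{21}n)}$.

**Satisfiable case.** The set $S$ has at most $K$ copies in total. The elements $\omega$ given by completeness have at least $K$ copies. Take $K$ of the latter and all copies of $S$. These at most $k$ vertices span $T$ edges.

**Unsatisfiable case.** Take any set of at most $k$ vertices. Let $g:U\to[0,1]$ and $f:W\to[0,1]$ record the fractions of copies chosen. Then
$$\mathbb Eg\le p^{-22},\qquad\mathbb Ef\le4/p.$$

Put $X(\omega)=\sum_{x\in F}f(q(\omega,x))$, and expand $\mathbb EX^{23}$. There are $O(p^j)$ tuples $(x_1,\dots,x_{23})$ with exactly $j$ distinct entries. Each contributes at most $(4/p)^j+p^{-23}$. To see this, use $f^2\le f$ and apply Theorem 2 with the unused functions equal to 1. Hence $\mathbb EX^{23}=O(1)$.

By Hölder's inequality, the number of spanned edges is at most
$$n_Un_W|U|\,\mathbb E[gX]\le 2Kp^{22}n_W\cdot O\big((p^{-22})^{22/23}\big)=O(Tp^{-1/23}).$$
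So the gap between the two cases is $\Omega(p^{1/23})$.

**Choice of $p$.** A prime of any desired magnitude can be found by exhaustive search within the time bound.

For (a), choose a constant $B\ge2$ with $(1-\varepsilon)(B+21)<B$, and take $\log p=\Theta(\log^Bn)$. The reduction runs in quasi-polynomial time, and $2^{(\log N)^{1-\varepsilon}}=p^{o(1)}$. An algorithm with this ratio would put 3SAT in QP.

For (b), fix $\delta>0$ and take $\log p=\Theta(n^\delta)$. Then $\log\log N=\Theta(\log n)$, so $N^{1/(\log\log N)^{22}}=p^{o(1)}$. A polynomial-time algorithm with this ratio would solve 3SAT in time $2^{O(n^{2\delta})}$. Since $\delta$ is arbitrary, this gives $\mathrm{NP}\subseteq\mathrm{SUBEXP}$. ∎

Passing to a random $k$-subset shows that, in the unsatisfiable case,
$$\text{every set of }O(k)\text{ vertices spans }O(Tp^{-1/23})\text{ edges}. \tag{15}$$

### 8.2 Proof of Corollary 3

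**Algorithm.** We use the sampling bound of [KSS26]. We may assume $d\ge2$. The all-zero assignment satisfies every constraint whose relation contains the zero tuple.

Among the other constraints, let $M(y)$ be the weight satisfied by selecting only the variable $y$. Let $B$ be a set of at most $k$ variables maximizing $\sum_{y\in B}M(y)$. By accessibility, this sum is at least the weight of these constraints satisfied by any feasible solution.

Keep each variable of $B$ with probability $1/d$. A given $y\in B$ in the scope of a constraint is the only kept variable in that scope with probability at least $1/(ed)$. For a fixed constraint, these events are disjoint. So the expected satisfied weight is at least $\sum_{y\in B}M(y)/(ed)$.

Derandomize by conditional expectations, and return the better of this solution and the all-zero assignment. The ratio is at most $ed+1$.

**Hardness.** We apply the gadget of [KSS26] to the graph of Section 8.1. An inaccessible relation has a tuple whose support contains no coordinate $i$ with $e_i$ in the relation. Inside that support, choose a minimal support $A$ of a tuple of the relation. Then $|A|\ge2$.

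Create a variable for each vertex and a constraint for each edge. Put the endpoints in two coordinates of $A$. Put $|A|-2$ variables, shared by all constraints, in the other coordinates of $A$. Put fresh private variables in all coordinates outside $A$. Set the budget to $k'=k+|A|-2$.

In the satisfiable case, selecting the dense subgraph and the shared variables gives value at least $T$.

By minimality of $A$, every satisfied constraint has both endpoints selected or has a selected private variable. In the unsatisfiable case, (15) therefore bounds the value by $O(Tp^{-1/23})+k'=O(Tp^{-1/23})$. The instance has size polynomial in that of the graph, so the choice of $p$ in Theorem 1(a) completes the proof. ∎

### 8.3 Proof of Corollary 4

We add a clique, as in [LMT26]. Use the graph of Section 8.1 with $n\le p\le2n$. Its left degrees are at most $D=pn_W=T/K$. Moreover $D=o(K)$, because $|W|\ge p^3$.

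Fix a large integer $J$. Replace each left vertex by $J$ copies. Add a disjoint clique with $(1+o(1))JT$ edges, which needs only $o(K)$ vertices. Require the solution to have at least $JK$ vertices.

In the satisfiable case, the clique and the copied dense subgraph together have edge-to-vertex ratio at least $(2-o(1))JD/(J+1)$.

In the unsatisfiable case, (15) shows that a feasible set of at most $J^2K$ vertices spans $o(T)$ edges outside the clique. Its ratio is at most $(1+o(1))D$. A larger set has ratio at most $D+(1+o(1))D/J$, by the bound on left degrees.

The gap is thus at least $2J^2/(J+1)^2-o(1)$, which exceeds $2-\varepsilon$ for large $J$. ∎
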